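\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,hyperref}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\EE}{{\mathbb E}}
\newcommand{\E}{\mathrm{e}}
\newcommand{\I}{\mathrm{i}}
\newcommand{\eps}{\varepsilon}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\spr}[2]{\left\langle #1 , #2 \right\rangle}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ld}{ld}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\im}{Im}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[Kotani theory in arbitrary dimension]{Kotani theory and absolutely continuous spectrum in arbitrary dimension}
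\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{absolutely continuous spectrum, Lyapunov exponents, ballistic transport, ergodic Schr\"odinger operators}

\begin{abstract}
I prove that an ergodic Schr\"odinger operator on $\Z^d$ has absolutely continuous spectrum wherever a positive fraction of its Lyapunov exponents vanish. Up to a null set, these are exactly the energies with ballistic transport, and exactly those with a solution whose mass in a box grows at most linearly in the side length.
\end{abstract}

\maketitle

\section{Introduction}

Fix $d\geq 1$, an ergodic measure preserving action $(T^n)_{n\in\Z^d}$ on a standard probability space $(\Omega,\PP)$, and a bounded measurable function $f:\Omega\to\R$. This paper is about the operators
\be
 H_\omega=\Delta+V_\omega,\qquad \Delta\psi(n)=\sum_{|e|_1=1}\psi(n+e),\qquad V_\omega(n)=f(T^n\omega)
\ee
on $\ell^2(\Z^d)$. For $d=1$, Kotani's theorem says that there is absolutely continuous spectrum wherever the Lyapunov exponent vanishes, and at these energies there are solutions which are bounded in the mean. Kr\"uger \cite{kr13} found absolutely continuous spectrum for small analytic quasi-periodic potentials in all dimensions. He pointed out that nothing like the one-dimensional theory is available for $d\geq2$, and asked for a description of this spectrum through solutions. My aim is to prove Kotani's theorem for every $d$ and to give such a description.

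The Lyapunov exponents are defined as follows. Write $n=(m,y)\in\Z\times\Z^{d-1}$ and $u_m=u(m,\cdot)$. The equation $H_\omega u=Eu$ reads $u_{m+1}+u_{m-1}+B_mu_m=Eu_m$, where $B_m$ is the Schr\"odinger operator on $\ell^2(\Z^{d-1})$ with potential $V_\omega(m,\cdot)$. The transfer matrix
\be
 \Phi_N(E)=A_{N-1}\cdots A_0,\qquad A_m=\begin{pmatrix}E-B_m&-1\\1&0\end{pmatrix},
\ee
is a bounded invertible operator on $\ell^2(\Z^{d-1})\oplus\ell^2(\Z^{d-1})$. With $\xi_1=(\delta_0,0)$ and $\xi_2=(0,\delta_0)$, define a measure $L_{N,E}$ of mass $2$ by
\be
 \int\varphi\,dL_{N,E}=\EE\sum_{s=1}^2\spr{\xi_s}{\varphi\big(\tfrac1N\log|\Phi_N(E)|\big)\xi_s}.
\ee
It counts singular values per unit area. As $N\to\infty$ it converges weakly to a measure $L_E$, the distribution of the Lyapunov exponents (Lemma~\ref{lem:det}). The fraction of exponents which vanish is
\be
 \nu(E)=\tfrac12L_E(\{0\})\in[0,1].
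\ee
Letting the $j$th coordinate play the role of $m$ gives $L^j_{N,E}$ and $\nu_j(E)$. Put
\be
 Z=\{E\in\R:\quad \nu_j(E)>0\text{ for some }j\}.
\ee
For $d=1$ this is the zero set of the usual Lyapunov exponent. For $V=0$, $\nu(E)$ is the fraction of transverse momenta $k$ with $|E-\sum_{j\geq2}2\cos k_j|\leq2$. I write $\Sigma_{\mathrm{ac}}(H)$ for the essential support of the absolutely continuous spectrum and $\Lambda_R=[-R,R]^d\cap\Z^d$.

\begin{theorem}\label{thm:main}
For Lebesgue almost every $E$ the following are equivalent.
\begin{enumerate}
 \item[(i)] $E\in Z$.
 \item[(ii)] A positive density of the singular values of the transfer matrices stay bounded above and below: $\inf_NL^j_{N,E}([-\frac MN,\frac MN])>0$ for some $j$ and $M$.
 \item[(iii)] Almost surely, $H_\omega u=Eu$ has a solution $u\neq0$ with
 \be\label{eq:linear}
  \sum_{n\in\Lambda_R}|u(n)|^2=O(R),\qquad R\to\infty.
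 \ee
\end{enumerate}
If they fail, then almost surely there is no such solution. For almost every $\omega$ we have $|Z\setminus\Sigma_{\mathrm{ac}}(H_\omega)|=0$.
\end{theorem}

If $\nu_j(E)>0$, the solution can be chosen so that \eqref{eq:linear} holds with the sum over the whole slab $|n_j|\leq R$. It is thus square summable on hyperplanes and bounded in the mean across them. There is no assumption on the regularity of $f$, on its size, or on the frequencies in the quasi-periodic case.

The theorem comes from an exact formula for $\nu_j$. Let $X_j$ be multiplication by $n_j$. By the mean ergodic theorem the asymptotic velocity
\be
 Q_j=\lim_{t\to\infty}\tfrac1t\big(\E^{\I tH}X_j\E^{-\I tH}-X_j\big)
\ee
exists as a strong limit on $L^2(\Omega;\ell^2(\Z^d))$. It commutes with $H$, and $\|Q_j\|\leq2$.

\begin{theorem}\label{thm:formula}
For every Borel set $I\subseteq\R$ and $1\leq j\leq d$,
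\be\label{eq:formula}
 \int_I\nu_j(E)\,dE=\pi\,\EE\spr{\delta_0}{|Q_j|\,\chi_I(H_\omega)\delta_0}.
\ee
In particular, there is ballistic transport at energies in $I$, meaning $Q_j\chi_I(H)\neq0$ for some $j$, if and only if $|Z\cap I|>0$.
\end{theorem}

So $t^{-2}\,\EE\||n|\E^{-\I tH_\omega}\delta_0\|^2$ has a positive limit if $|Z|>0$ and tends to zero otherwise. The formula also gives $\int\nu_j\,dE\leq4$, which for $d=1$ is the inequality $|Z|\leq4$ of Deift and Simon \cite{ds83}.

I do not claim that $Z$ is all of $\Sigma_{\mathrm{ac}}$ when $d\geq2$. By Theorem~\ref{thm:formula}, absolutely continuous spectrum with slower than ballistic transport lies outside $Z$. Such spectrum exists in related covariant models \cite{bsb00}. It is also expected in the Anderson model for $d\geq3$, where absolute continuity has recently been announced \cite{oai26}. To describe all of $\Sigma_{\mathrm{ac}}$, one has to weaken \eqref{eq:linear}. Say that a solution $u$ has \emph{finite flux} if it is the pointwise limit of finitely supported functions $u_k$ with
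\be\label{eq:flux}
 \|(H-E)u_k\|\to0,\qquad\sup_k\|u_k\|\,\|(H-E)u_k\|<\infty.
\ee
Solutions satisfying \eqref{eq:linear} have finite flux. The next statement is elementary, and it needs no ergodicity.

\begin{proposition}\label{prop:flux}
Let $H=\Delta+V$ with $V:\Z^d\to\R$ bounded. For almost every $E$, the solutions of finite flux span a space whose dimension is the multiplicity of the absolutely continuous spectrum at $E$. In particular, for almost every $E$, we have $E\in\Sigma_{\mathrm{ac}}(H)$ if and only if there is a nonzero solution of finite flux.
\end{proposition}

\bigskip

Here are two ways of showing that $Z$ is large. The first extends to all dimensions a theorem of Last \cite{l93} on periodic approximants; compare also \cite{ad05}.

\begin{corollary}\label{cor:usc}
Let $\PP_k$ and $\PP$ be ergodic laws of potentials on $[-C,C]^{\Z^d}$ with $\PP_k\to\PP$ weakly. Then $\int(\nu_j^{(k)}-\nu_j)_+\,dE\to0$. Hence, for $\PP$-almost every potential,
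\be
 |\Sigma_{\mathrm{ac}}(H)|\geq\limsup_{k\to\infty}\int\nu_j^{(k)}(E)\,dE.
\ee
\end{corollary}

For a periodic potential, the last integral is $\pi$ times the mean speed of the Bloch waves in direction $j$.

The second way is Aubry duality. Let $V_\theta(n)=f(\theta+\alpha n)$, where $f\in L^\infty(\T^b)$ is real and $\alpha$ is a $b\times d$ matrix for which the action is ergodic. With $W(x)=\sum_j2\cos(2\pi x_j)$, the dual operators on $\ell^2(\Z^b)$ are
\be
 \widehat H_x\psi(k)=W(x+\alpha^{t}k)\psi(k)+\sum_{l\in\Z^b}\hat f(l)\psi(k-l),\qquad x\in\T^d.
\ee

\begin{corollary}\label{cor:dual}
Let $I$ be a Borel set. Suppose that, for $x$ in a set of positive measure, $\widehat H_x$ has an eigenvector $\psi\in\ell^2(\Z^b)$ with eigenvalue in $I$ and with
\be\label{eq:groupvel}
 \sum_k\nabla W(x+\alpha^tk)\,|\psi(k)|^2\neq0.
\ee
Then $|Z\cap I|>0$. So $H_\theta$ has absolutely continuous spectrum in $I$ for almost every $\theta$.
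\end{corollary}

Condition \eqref{eq:groupvel} holds if $\nabla W(x)\neq0$ and $\psi$ is close enough to $\delta_0$. These are the eigenvectors built in \cite[Theorem~2.2]{kr13} by the methods of Bourgain \cite{b07}, so the spectrum found there meets $Z$ in a set of positive measure. The corollary asks for no simplicity of the eigenvalue, no regularity in $x$, and no decay of $\psi$ beyond $\ell^2$. On the other hand it gives almost every phase, whereas \cite{kr13} treats all of them.

\bigskip

I now turn to earlier work. Kotani's theorem is from \cite{ko84}, the discrete case is in \cite{s83}, and the solutions were constructed in \cite{ds83}; see \cite{d07} for a survey. Kotani and Simon \cite{ks88} extended the theory to strips of finite width, and \cite{oc21} to matrix Jacobi operators. I know of no earlier version with infinite cross section. The part of Kotani theory concerning determinism of the potential is not treated here. For $d=1$, formulas relating the asymptotic velocity to the density of states appear in \cite{ka16,gk23}. Ballistic transport for quasi-periodic operators on $\R^d$ at high energy is proved perturbatively in \cite{kps21}.

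In one dimension, the relation between solutions and spectral type is settled by subordinacy theory \cite{gp87,jl99} and by \cite{ls99}. In higher dimensions, Kiselev and Last \cite{kl00} showed that \eqref{eq:linear}, even along a subsequence, implies absolutely continuous spectrum. They asked which further properties of solutions determine the spectrum or the transport completely. Theorems~\ref{thm:main} and \ref{thm:formula} show that, for ergodic operators, \eqref{eq:linear} detects precisely the ballistic energies. Other criteria, in terms of transfer matrices between finite shells, are given in \cite{sa21,bst26}.

\bigskip

The proof does not follow Kotani's argument with Weyl functions. It uses the imaginary vector potential of Hatano and Nelson \cite{hn96}. The link between the determinant of this non-self-adjoint operator and the Lyapunov exponents is known for $d=1$ \cite{gk98} and for strips \cite{mo09}. For infinite cross section I use the Brown measure and a theorem of Haagerup and Schultz \cite{hs09}. The connection of these with Lyapunov exponents appears in \cite{dys09,bhl21}. The test function argument of Section~\ref{sec:cutoff} is adapted from \cite{kl00}. The main new steps are a sum rule which bounds $\int\nu$ by the velocity, and a sharp pointwise bound in the opposite direction.

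\section{Strategy of the proof}

We work in the direction $j=1$ and drop the index unless several directions occur. Consider measurable, essentially bounded families $a=(a_\omega)$ of operators on $\ell^2(\Z^d)$. Such a family is covariant under $n$ if its matrix elements satisfy $a_{T^n\omega}(k,l)=a_\omega(k+n,l+n)$. Let $\mathcal A$ be the von Neumann algebra of families covariant under all $n$. Let $\mathcal B\supseteq\mathcal A$ be that of families covariant under all $n=(0,y)$. They carry the traces per unit volume and per unit area,
\be
 \tau(a)=\EE\,a(0,0),\qquad\Tr(a)=\sum_{m\in\Z}\EE\,a\big((m,0),(m,0)\big).
\ee
Both are faithful and normal; $\tau$ is finite and $\Tr$ is semifinite. We write $\|a\|_\tau=\tau(a^*a)^{1/2}$, and $\|\cdot\|_1$, $\|\cdot\|_2$ for the trace and Hilbert--Schmidt norms of $\Tr$. The rank $\rk a$ is $\Tr$ of the support projection of $a$. As for matrices,
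\be
 \rk(abc)\leq\rk b,\qquad\|a\|_1\leq\|a\|\rk a,\qquad\|ab\|_1\leq\|a\|_2\|b\|_2.
\ee

Let $S\psi(m,y)=\psi(m-1,y)$, so that $H=S+S^*+B$ with $B=\bigoplus_mB_m$. The current and its time average are
\be
 J=\I[H,X]=\I(S^*-S),\qquad J_t=\frac1t\int_0^t\E^{\I sH}J\E^{-\I sH}\,ds.
\ee
Conjugation by $\E^{\I sH}$ is unitary for $\|\cdot\|_\tau$. So $\|J_t-Q\|_\tau\to0$, where $Q\in\mathcal A$ is self-adjoint, commutes with $H$, and has norm at most $2$. A bounded sequence which converges in $\|\cdot\|_\tau$ converges strongly on $L^2(\Omega;\ell^2(\Z^d))$. Moreover,
\be\label{eq:JQ}
 \tau(Ja)=\tau(Qa)\qquad\text{if $a\in\mathcal A$ commutes with $H$.}
\ee
An integration by parts gives
\be\label{eq:F}
 J_t-J=\I[H,F_t],\qquad F_t=\int_0^t\Big(1-\frac st\Big)\E^{\I sH}J\E^{-\I sH}\,ds\in\mathcal A.
\ee

We use three known results. In the first two, $a$ and $b$ belong to a von Neumann algebra with a faithful normal finite trace $\tau$. We write $\ld(a)=\tau(\log|a|)\in[-\infty,\infty)$ for the logarithm of the Fuglede--Kadison determinant.
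\begin{enumerate}
 \item[(A)] (\cite{fk52,br86}, see also \cite[Section~2]{hs07}.) We have $\ld(ab)=\ld(a)+\ld(b)$. There is a unique measure $\mu_a$ of mass $\tau(1)$ on the spectrum of $a$, the Brown measure, with $\ld(a-z)=\int\log|w-z|\,d\mu_a(w)$ for all complex $z$. It satisfies $\int\log^+|w|\,d\mu_a(w)\leq\tau(\log^+|a|)$.
 \item[(B)] (\cite[Theorem~8.1]{hs09}.) The spectral distribution of $|a^N|^{1/N}$ with respect to $\tau$ converges weakly to the image of $\mu_a$ under $w\mapsto|w|$.
 \item[(C)] (\cite[Theorem~1]{ye77}.) Let $\beta$ be a trace preserving automorphism of $\mathcal B$, let $a\in\mathcal B$ be positive with $\Tr a<\infty$, and let $\lambda>0$. There is a projection $e\in\mathcal B$ with $\Tr(1-e)\leq c_0\Tr(a)/\lambda$ and $\|e\sum_{m=0}^{N}\beta^m(a)\,e\|\leq\lambda(N+1)$ for all $N\geq0$. Here $c_0$ is an absolute constant.
\end{enumerate}
Result (B) is stated in \cite{hs09} for II$_1$ factors. It applies here because, once the trace is normalized, our algebra embeds into such a factor with the trace preserved.

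The proof consists of four propositions. The first bounds the total amount of vanishing exponents.

\begin{proposition}\label{prop:sum}
We have $\int_\R\nu(E)\,dE\leq\pi\,\tau(|Q|)$.
\end{proposition}

The second goes in the opposite direction, one energy at a time.

\begin{proposition}\label{prop:lower}
The measure $I\mapsto\pi\,\tau(|Q|\chi_I(H))$ has a density $q$ with $0\leq q\leq1$. For almost every $E$ there is $\rho(E)<\infty$ such that, for all $N\geq1$ and $M>0$,
\be\label{eq:lower}
 q(E)\leq\tfrac12L_{N,E}\big([-\tfrac MN,\tfrac MN]\big)+4\rho(E)\E^{-M}.
\ee
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:formula}]
By weak convergence, for every $\eps>0$,
\be\label{eq:port}
 \limsup_{N\to\infty}L_{N,E}\big([-\tfrac MN,\tfrac MN]\big)\leq L_E([-\eps,\eps]).
\ee
Let $N\to\infty$, $\eps\to0$ and then $M\to\infty$ in \eqref{eq:lower}. This gives $q\leq\nu$ almost everywhere. By Proposition~\ref{prop:sum}, $\int\nu\leq\int q$. Hence $\nu=q$ almost everywhere, which is \eqref{eq:formula}. The last claim holds because $\tau$ is faithful.
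\end{proof}

The other two propositions concern solutions. Note first that, for fixed $C$, the pairs $(V,E)$ admitting a solution with $u(0)=1$ and $\sum_{\Lambda_R}|u|^2\leq CR$ for all $R\geq1$ form a closed set in the product topology. This follows by a diagonal argument, and it remains true with slabs in place of $\Lambda_R$. So the existence of a nonzero solution with \eqref{eq:linear}, or with its slab version, is a jointly measurable condition on $(\omega,E)$. It is translation invariant, so it has probability $0$ or $1$ for each $E$.

\begin{proposition}\label{prop:exist}
For almost every $E$ with $q(E)>0$, there is almost surely a solution $u\neq0$ with $\sum_{|m|\leq N}\|u_m\|^2=O(N)$.
\end{proposition}

\begin{proposition}\label{prop:nonexist}
For almost every $E$ with $q_1(E)=\dots=q_d(E)=0$, almost surely no solution $u\neq0$ satisfies \eqref{eq:linear}.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
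We know that $\nu_j=q_j$ almost everywhere. So (i) implies (ii) by \eqref{eq:lower}, and (ii) implies (i) by \eqref{eq:port}. The statements about (iii) are Propositions~\ref{prop:exist} and \ref{prop:nonexist}. By Fubini's theorem, for almost every $\omega$ there is a solution with \eqref{eq:linear} at almost every $E\in Z$. It has finite flux by \eqref{eq:cutoff} below, so Proposition~\ref{prop:flux} gives the last claim.
\end{proof}

\section{A sum rule for the exponents: Proof of Proposition~\ref{prop:sum}}

For $\kappa\geq0$ and $E\in\R$, put
\be
 H_\kappa=\E^{\kappa}S^*+\E^{-\kappa}S+B\in\mathcal A,\qquad D(\kappa,E)=\ld(H_\kappa-E).
\ee
For real $E$ the transfer matrices preserve a Hermitian form:
\be\label{eq:sympl}
 \Phi_N^*\Gamma\Phi_N=\Gamma,\qquad\Gamma=\begin{pmatrix}0&-\I\\ \I&0\end{pmatrix}.
\ee
Since $\Gamma=\Gamma^*=\Gamma^{-1}$, it follows that $\Gamma|\Phi_N|\Gamma=|\Phi_N|^{-1}$. In particular $L_{N,E}$ is even.

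\begin{lemma}\label{lem:det}
For every $E\in\R$, the measures $L_{N,E}$ converge weakly to a compactly supported even measure $L_E$, and
\be\label{eq:det}
 D(\kappa,E)=\frac12\int\max(\kappa,|\gamma|)\,dL_E(\gamma).
\ee
\end{lemma}

\begin{proof}
We work with $2\times2$ matrices over $\mathcal A$. The trace is the sum of $\tau$ over the two diagonal entries. Let
\[
 \mathcal T=\begin{pmatrix}S(E-B)&-S\\S&0\end{pmatrix},\qquad\text{so that}\qquad(\mathcal Tw)_{m+1}=A_mw_m.
\]
The operator $|\mathcal T^N|$ preserves each layer $\{m\}\times\Z^{d-1}$, and it acts on the layer $m=0$ as $|\Phi_N|$. So $L_{N,E}$ is the spectral distribution of $\log(|\mathcal T^N|^{1/N})$. As $\mathcal T$ is invertible, these measures are supported in a fixed compact set. By (B) they converge to the image $L_E$ of $\mu_{\mathcal T}$ under $w\mapsto\log|w|$.

Conjugation by $\E^{\I\theta X}$ is a trace preserving automorphism which sends $\mathcal T$ to $\E^{\I\theta}\mathcal T$. Hence $\ld(\zeta-\mathcal T)$ depends only on $|\zeta|$. Averaging over the circle $|\zeta|=\E^\kappa$ gives
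\[
 \ld(\E^\kappa-\mathcal T)=\int\max(\kappa,\gamma)\,dL_E(\gamma)
 =\kappa+\frac12\int\max(\kappa,|\gamma|)\,dL_E(\gamma).
\]
The second equality uses that $L_E$ is even and has mass $2$.

On the other hand, the Schur complement of the lower right entry of $\E^\kappa-\mathcal T$ is $S(H_\kappa-E)$. So $\E^\kappa-\mathcal T$ is the diagonal matrix with entries $S(H_\kappa-E)$ and $\E^\kappa$, multiplied on each side by a unipotent triangular matrix. These two factors have spectrum $\{1\}$, so their $\ld$ is zero. By (A), $\ld(\E^\kappa-\mathcal T)=\kappa+D(\kappa,E)$.
\end{proof}

For $\kappa=0$ this is a Thouless formula. Subtracting that case, we find
\be\label{eq:slope}
 \frac{D(\kappa,E)-D(0,E)}{\kappa}=\frac12\int\Big(1-\frac{|\gamma|}{\kappa}\Big)_+dL_E(\gamma)\ \searrow\ \nu(E)\qquad\text{as }\kappa\searrow0.
\ee
In particular $\nu$ is a Borel function. Next we integrate over the energy.

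\begin{lemma}\label{lem:int}
We have $\int_\R\big(D(\kappa,E)-D(0,E)\big)\,dE=\pi\int|\im w|\,d\mu_{H_\kappa}(w)$.
\end{lemma}

\begin{proof}
Uniformly for $w$ in a compact set,
\[
 \int_{-R}^R\log|E-w|\,dE=2R\log R-2R+\pi|\im w|+O(R^{-1}).
\]
Integrate this against $\mu_{H_\kappa}-\mu_H$, which has total mass zero, and note that $\mu_H$ is supported on $\R$. By \eqref{eq:slope} the integrand in the lemma is nonnegative, so we may let $R\to\infty$.
\end{proof}

\begin{lemma}\label{lem:weyl}
For $a\in\mathcal A$ we have $\int|\im w|\,d\mu_a(w)\leq\tau(|\im a|)$.
\end{lemma}

\begin{proof}
Apply the inequality in (A) to $1-\I sa$ with $s$ real. We have $\log|1-\I sa|=s\im a+O(s^2)$ in norm, and the same expansion holds for scalars. Therefore
\[
 \int(s\im w)_+\,d\mu_a(w)\leq\tau\big((s\im a)_+\big)+O(s^2).
\]
Add the inequalities for $s$ and $-s$, divide by $|s|$, and let $s\to0$.
\end{proof}

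The Brown measure is invariant under similarity, while the bound in Lemma~\ref{lem:weyl} is not. We use this freedom to replace the current by its time average.

\begin{proof}[Proof of Proposition~\ref{prop:sum}]
Fix $t>0$. We have $H_\kappa=H-\I\kappa J+O(\kappa^2)$. By \eqref{eq:F},
\[
 \E^{-\kappa F_t}H_\kappa\E^{\kappa F_t}=H-\I\kappa J+\kappa[H,F_t]+O(\kappa^2)=H-\I\kappa J_t+O(\kappa^2).
\]
The errors are in operator norm, with constants depending on $t$. By (A), this operator has the same Brown measure as $H_\kappa$. So \eqref{eq:slope} and Lemmas~\ref{lem:int} and \ref{lem:weyl} give
\[
 \int_\R\nu(E)\,dE\leq\frac\pi\kappa\int|\im w|\,d\mu_{H_\kappa}(w)\leq\pi\,\tau(|J_t|)+O(\kappa).
\]
Let $\kappa\to0$, and then let $t\to\infty$ using $\tau(|J_t-Q|)\leq\|J_t-Q\|_\tau\to0$.
\end{proof}

\section{The current through a hyperplane: Proof of Proposition~\ref{prop:lower}}

From now on $z=E+\I\eta$ with $0<\eta\leq1$, and $G=(H-z)^{-1}$. Thus $\im G=\eta GG^*$. Let $\Pi_m$ be the projection onto the layer $m$, and let $\Pi=\Pi_0+\Pi_{-1}$. We identify the range of $\Pi$ with the space of Cauchy data $(u_0,u_{-1})$. Then $\Phi_N$ and $\Gamma$ become elements of $\Pi\mathcal B\Pi$, and $L_{N,E}$ is a spectral distribution with respect to $\Tr$. Note that $\Tr\Pi=2$.

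Let $\Theta$ be multiplication by $\frac12\sgn(m+\frac12)$. A direct computation shows that
\be\label{eq:Gamma}
 \Gamma=\I[H,\Theta],\qquad\Tr(\Gamma a)=\tau(Ja)\quad\text{for }a\in\mathcal A,
\ee
where the second identity uses covariance in the direction $m$. So $\Gamma$ is the current between the layers $-1$ and $0$. Define
\be
 C_N=\sqrt\eta\,\Pi(S^*)^NG,\qquad K=C_0^*\Gamma C_0=\eta\,G^*\Gamma G.
\ee
The operator $C_N$ sends $\xi$ to the Cauchy data $(\psi_N,\psi_{N-1})$ of $\psi=\sqrt\eta\,G\xi$.

\begin{lemma}\label{lem:K}
We have $\|K\|\leq\frac12$ and $\tau(|Q|\im G)\leq\|K\|_1\leq1$.
\end{lemma}

\begin{proof}
Let $\varphi=G\xi$. Since $\Gamma=\I[H-E,\Theta]$ and $\|\Theta\|=\frac12$,
\[
 \eta|\spr{\varphi}{\Gamma\varphi}|\leq\eta\|\varphi\|\,\|(H-E)\varphi\|
 \leq\tfrac12\big(\|(H-E)\varphi\|^2+\eta^2\|\varphi\|^2\big)=\tfrac12\|\xi\|^2.
\]
This proves $\|K\|\leq\frac12$. As $\rk K\leq2$, we get $\|K\|_1\leq1$. Finally, $\sgn Q$ commutes with $H$. So \eqref{eq:JQ} and \eqref{eq:Gamma} give
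\[
 \tau(|Q|\im G)=\tau(J\sgn(Q)\im G)=\Tr(\Gamma\sgn(Q)\im G)=\Tr(\sgn(Q)K)\leq\|K\|_1.\qedhere
\]
\end{proof}

The function $\tau(|Q|\im G)$ is the Poisson integral of the measure in Proposition~\ref{prop:lower}. It is bounded by $1$, so this measure has a density $q\leq1$. Call $E$ \emph{regular} if
\be
 \lim_{\eta\to0}\tau(|Q|\im G)=q(E),\qquad\rho(E):=\sup_{0<\eta\leq1}\tau(\im G)<\infty.
\ee
By Fatou's theorem on Poisson integrals, almost every $E$ is regular. At such $E$,
\be\label{eq:qK}
 q(E)\leq\liminf_{\eta\to0}\|K\|_1,\qquad\|C_N\|_2^2=2\tau(\im G)\leq2\rho(E)\quad\text{for all }N.
\ee

\begin{lemma}\label{lem:transfer}
If $E$ is regular and $N\geq1$, then $\limsup_{\eta\to0}\|\Phi_N(E)C_0\|_2^2\leq2\rho(E)$.
\end{lemma}

\begin{proof}
Since $\|(H-E)G\|\leq1$, the function $\psi=\sqrt\eta\,G\xi$ satisfies
\be\label{eq:approx}
 \|(H-E)\psi\|\leq\sqrt\eta\,\|\xi\|.
\ee
Solving the recursion over $N$ layers gives $\|C_N-\Phi_N(E)C_0\|\leq c\sqrt\eta$, with $c$ independent of $\eta$. This difference has rank at most $2$, so it also tends to zero in $\|\cdot\|_2$. Now use \eqref{eq:qK}.
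\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:lower}]
Let $E$ be regular. Let $p_u$, $p_c$, $p_s$ be the spectral projections of $|\Phi_N(E)|$ for $(\E^M,\infty)$, $[\E^{-M},\E^M]$ and $(0,\E^{-M})$. Their sum is $\Pi$. From $\Gamma|\Phi_N|\Gamma=|\Phi_N|^{-1}$ we get $\Gamma p_s=p_u\Gamma$. Thus $K=K'+K''$ with
\[
 K'=C_0^*\Gamma p_cC_0,\qquad K''=C_0^*\Gamma p_uC_0+C_0^*p_u\Gamma C_0.
\]
We have $\rk K'\leq\Tr p_c=L_{N,E}([-\frac MN,\frac MN])$. We also have $\|p_uC_0\|_2\leq\E^{-M}\|\Phi_NC_0\|_2$, so \eqref{eq:qK} and Lemma~\ref{lem:transfer} yield
\[
 \limsup_{\eta\to0}\|K''\|_1\leq\limsup_{\eta\to0}2\|C_0\|_2\|p_uC_0\|_2\leq4\rho(E)\E^{-M}.
\]
Let $p$ be the projection onto the orthogonal complement of $\ker K'$. Then $K=Kp+K''(1-p)$. By Lemma~\ref{lem:K},
\[
 \|K\|_1\leq\tfrac12\Tr p+\|K''\|_1\leq\tfrac12\Tr p_c+\|K''\|_1.
\]
Letting $\eta\to0$ and using \eqref{eq:qK} proves \eqref{eq:lower}.
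\end{proof}

\section{Constructing solutions: Proof of Proposition~\ref{prop:exist}}

Fix a regular $E$ with $q=q(E)>0$, and write $\rho=\rho(E)$. The solution will be a limit of functions $\sqrt\eta\,G\xi$. The maximal inequality (C) selects those $\xi$ for which these functions are bounded in the mean.

\begin{lemma}\label{lem:proj}
There is $\lambda<\infty$ such that for all small $\eta$ there is a projection $e\in\mathcal B$ with $\|C_0e\|_2^2\geq q/2$ and the following property. For almost every $\omega$ and every unit vector $\xi$ in the range of $e_\omega$, the function $\psi=\sqrt\eta\,G\xi$ satisfies
\be\label{eq:slab}
 \sum_{|m|\leq N}\|\psi_m\|^2\leq2\lambda(N+1)\qquad\text{for all }N\geq0.
\ee
\end{lemma}

\begin{proof}
The formula $\beta(a)_\omega=S\,a_{T^{(1,0)}\omega}\,S^*$ defines a trace preserving automorphism of $\mathcal B$. It fixes every element of $\mathcal A$ and sends $\Pi_m$ to $\Pi_{m+1}$. Let $a=\eta\,G^*\Pi_0G$. Then
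\[
 \Tr a=\tau(\im G)\leq\rho,\qquad\beta^m(a)=\eta\,G^*\Pi_mG.
\]
Apply (C) to $\beta$ and to $\beta^{-1}$ with $\lambda=8c_0\rho/q$. Let $e$ be the projection onto the intersection of the two ranges. Then $\Tr(1-e)\leq q/4$. Since $\|\psi_m\|^2=\spr{\xi}{\beta^m(a)\xi}$, we obtain \eqref{eq:slab}.

Now write $K=eKe+(1-e)K+eK(1-e)$. As $\|K\|\leq\frac12$,
\[
 \|K\|_1\leq\|C_0e\|_2^2+\Tr(1-e).
\]
By \eqref{eq:qK}, the left side is at least $3q/4$ for small $\eta$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:exist}]
Let $w_\eta(\omega)$ be the larger of the two numbers $\|eC_0^*\delta_n\|^2$ with $n=(0,0)$ and $n=(-1,0)$. Their expectations add up to $\|C_0e\|_2^2$, so $\EE\,w_\eta\geq q/4$. By \eqref{eq:slab} with $N=1$, we have $w_\eta\leq\|C_0e\|^2\leq4\lambda$. Fix a sequence $\eta_k\to0$. Fatou's lemma gives $\EE\limsup_kw_{\eta_k}\geq q/4$. So $\limsup_kw_{\eta_k}(\omega)>0$ with positive probability.

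Take such an $\omega$. Pass to a subsequence along which $w_{\eta_k}(\omega)\geq c>0$ and the maximum is attained at the same site $n$. Let $\xi^{(k)}$ be the normalization of $eC_0^*\delta_n$ for $\eta=\eta_k$, and put $\psi^{(k)}=\sqrt{\eta_k}\,G\xi^{(k)}$. Then
\[
 \psi^{(k)}(n)=\|eC_0^*\delta_n\|\geq\sqrt c.
\]
By \eqref{eq:slab}, a further subsequence converges pointwise to a function $u\neq0$, and $u$ satisfies \eqref{eq:slab} as well. By \eqref{eq:approx}, $H_\omega u=Eu$. So the required solution exists with positive probability, and hence almost surely.
\end{proof}

\section{Cutting off solutions: Proof of Propositions~\ref{prop:nonexist} and \ref{prop:flux}}
\label{sec:cutoff}

Let $u$ be a solution with $\sum_{\Lambda_R}|u|^2\leq CR$ for all $R\geq1$. For an integer $R\geq1$, put
\[
 u^R(n)=\min\big(1,(2-|n|_\infty/R)_+\big)\,u(n).
\]
The cutoff changes by at most $1/R$ between neighboring sites. So $(H-E)u^R$ is supported in $R\leq|n|_\infty\leq2R$, and
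\be\label{eq:cutoff}
 \|u^R\|\leq C_1R^{1/2},\qquad\|(H-E)u^R\|\leq C_1R^{-1/2},
\ee
where $C_1$ depends only on $C$ and $d$. We compare this with the spreading of the Green's function.

\begin{lemma}\label{lem:spread}
Let $I$ be a bounded Borel set on which $q_j=0$. Then
\be
 \lim_{\eta\to0}\ \eta^3\int_I\EE\|X_jG\delta_0\|^2\,dE=0.
\ee
\end{lemma}

\begin{proof}
We drop the index $j$. From $[X,G]=-\I GJG$ and $X\delta_0=0$ we get $\EE\|XG\delta_0\|^2=\|GJG\|_\tau^2$. By \eqref{eq:F},
\[
 GJG=GQG+G(J_t-Q)G-\I(F_tG-GF_t).
\]
We have $\|G\|\leq1/\eta$ and $\eta\int_\R\|Ga\|_\tau^2\,dE=\pi\|a\|_\tau^2$ for $a\in\mathcal A$. So the second and third terms satisfy
\[
 \eta^3\int_\R\|G(J_t-Q)G\|_\tau^2\,dE\leq\pi\|J_t-Q\|_\tau^2,\qquad
 \eta^3\int_\R\|F_tG-GF_t\|_\tau^2\,dE\leq4\pi\eta^2\|F_t\|^2.
\]
For the first term,
\[
 \eta^3\|GQG\|_\tau^2\leq\tau(Q^2\im G)\leq2\tau(|Q|\im G).
\]
This is at most $2$, and it tends to $2q(E)=0$ for almost every $E\in I$. Let $\eta\to0$ and then $t\to\infty$.
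\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:nonexist}]
Let $I$ be a bounded Borel set on which all $q_j$ vanish. Let $\mathcal E$ be the set of $(\omega,E)\in\Omega\times I$ admitting a solution with $u(0)=1$ and $\sum_{\Lambda_R}|u|^2\leq CR$ for all $R\geq1$. By translation invariance, it suffices to show that $\mathcal E$ has measure zero for each $C$.

Let $(\omega,E)\in\mathcal E$. We have $1=u^R(0)=\spr{G^*\delta_0}{(H-z)u^R}$. As $H$ is real, $G^*\delta_0$ is the complex conjugate of $G\delta_0$. So \eqref{eq:cutoff} and the support property give
\[
 1\leq C_1R^{-3/2}\big\||n|G\delta_0\big\|+C_1\eta R^{1/2}\|G\delta_0\|.
\]
Fix $\eps>0$. For $\eta<\eps$, take $R=\lceil\eps/\eta\rceil\leq2\eps/\eta$. Squaring, we get
\[
 1\leq2C_1^2\eps^{-3}\eta^3\sum_j\|X_jG\delta_0\|^2+4C_1^2\eps\,\im G(0,0).
\]
Integrate over $\mathcal E$ and let $\eta\to0$. The first term vanishes in the limit by Lemma~\ref{lem:spread}, and $\int_\R\im G(0,0)\,dE=\pi$. Thus the measure of $\mathcal E$ is at most $4\pi C_1^2\eps$, where $\eps$ is arbitrary.
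\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:flux}]
Almost every $E$ is not an eigenvalue and is such that all the limits $r(n,n')=\lim_{\eta\to0}(\im G)(n,n')$ exist and are finite. The matrix $r$ is positive semidefinite. It is $\pi$ times the density of the matrix spectral measure of the basis $(\delta_n)$, so its rank is the multiplicity in question for almost every $E$. Below, $g$ denotes a finitely supported function.

We first show that $rg$ is a solution of finite flux. The functions $v_\eta=(\im G)g$ converge pointwise to $rg$, and
\[
 \|(H-E)v_\eta\|^2+\eta^2\|v_\eta\|^2=\|(H-z)v_\eta\|^2=\eta\spr{g}{(\im G)g}.
\]
Hence $\|(H-E)v_\eta\|\to0$ and $2\|v_\eta\|\,\|(H-E)v_\eta\|\leq\spr{g}{(\im G)g}$, which is bounded. Truncating $v_\eta$ far enough out gives \eqref{eq:flux}.

Conversely, let $u\neq0$ have finite flux. Put $\eta_k=\|(H-E)u_k\|/\|u_k\|$. For large $k$ this is positive, and it tends to zero. With $z=E+\I\eta_k$,
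\[
 |\spr{g}{u_k}|^2\leq\|G^*g\|^2\|(H-z)u_k\|^2=2\spr{g}{(\im G)g}\,\|u_k\|\,\|(H-E)u_k\|.
\]
In the limit, $|\spr gu|^2\leq C\spr{g}{rg}$. So $u$ annihilates every $g$ with $rg=0$. If $r$ has finite rank, such $u$ form a space of dimension equal to that rank. If $r$ has infinite rank, the functions $rg$ already span an infinite dimensional space.
\end{proof}

\section{Approximants and duality: Proof of the corollaries}

\begin{proof}[Proof of Corollary~\ref{cor:usc}]
Let $D_k$ be the function $D$ for the law $\PP_k$. For a polynomial $p$, the quantity $\tau(p(|H_\kappa-E|^2))$ is the expectation of a continuous function of finitely many values of the potential. By polynomial approximation, $\tau(\log(|H_\kappa-E|^2+\eps))$ is weakly continuous in the law. Taking the infimum over $\eps>0$, we get
\[
 \limsup_{k\to\infty}D_k(\kappa,E)\leq D(\kappa,E)\qquad\text{for all }\kappa,E.
\]
In the same way, the density of states measures converge weakly. The map $w\mapsto\log|\cdot-w|$ is continuous into $L^1_{\mathrm{loc}}(\R)$, so $D_k(0,\cdot)\to D(0,\cdot)$ in $L^1_{\mathrm{loc}}(\R)$.

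Every subsequence thus has a further subsequence along which $D_k(0,E)\to D(0,E)$ almost everywhere. Along it, \eqref{eq:slope} gives
\[
 \limsup_{k\to\infty}\nu^{(k)}(E)\leq\inf_{\kappa>0}\frac{D(\kappa,E)-D(0,E)}{\kappa}=\nu(E)
\]
almost everywhere. By Theorem~\ref{thm:formula}, the $\nu^{(k)}$ vanish almost everywhere outside a fixed bounded interval. So dominated convergence proves the first claim. The second follows from $\int\nu\leq|Z|$ and Theorem~\ref{thm:main}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:dual}]
The formula
\[
 \Psi(\theta,n)=\int_{\T^d}\sum_{k\in\Z^b}\psi(x,k)\,\E^{2\pi\I(k\cdot(\theta+\alpha n)+n\cdot x)}\,dx
\]
defines a unitary map from $L^2(\T^d;\ell^2(\Z^b))$ onto $L^2(\T^b;\ell^2(\Z^d))$. Under it, $H$ corresponds to $(\widehat H_x)$. The current in direction $j$ corresponds to $(\widehat J_x)$, where $\widehat J_x$ is multiplication by $\frac1{2\pi}\partial_jW(x+\alpha^tk)$. Let $\widehat J_{x,t}$ denote the time averages of $\widehat J_x$.

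Suppose that $|Z\cap I|=0$. Then $Q_j\chi_I(H)=0$ for all $j$ by Theorem~\ref{thm:formula}, so $\widehat J_{\cdot,t}\,\chi_I(\widehat H_\cdot)\to0$ strongly. Apply this to the constant functions $x\mapsto\delta_k$ and use a diagonal argument. We obtain a sequence of times along which $\widehat J_{x,t}\,\chi_I(\widehat H_x)\to0$ strongly for almost every $x$. If $\psi$ is an eigenvector of $\widehat H_x$, then
\[
 \langle\psi,\widehat J_{x,t}\psi\rangle=\langle\psi,\widehat J_x\psi\rangle\qquad\text{for all }t.
\]
So for almost every $x$, the sum in \eqref{eq:groupvel} vanishes for every eigenvector with eigenvalue in $I$. This contradicts the hypothesis. The last claim follows from Theorem~\ref{thm:main}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ad05} A.\ Avila, D.\ Damanik, \emph{Generic singular spectrum for ergodic Schr\"odinger operators}, Duke Math.\ J.\ 130 (2005).

\bibitem{bsb00} J.\ Bellissard, H.\ Schulz-Baldes, \emph{Subdiffusive quantum transport for 3D Hamiltonians with absolutely continuous spectra}, J.\ Stat.\ Phys.\ 99 (2000).

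\bibitem{bst26} B.\ Berm\'udez-C\'ardenas, C.\ Sadel, A.\ Taarabt, \emph{Multiplicity criteria for the absolutely continuous spectrum of finite hopping Hermitian operators}, arXiv:2611.24407.

\bibitem{b07} J.\ Bourgain, \emph{Anderson localization for quasi-periodic lattice Schr\"odinger operators on $\Z^d$, $d$ arbitrary}, Geom.\ Funct.\ Anal.\ 17 (2007).

\bibitem{bhl21} L.\ Bowen, B.\ Hayes, Y.\ Lin, \emph{A multiplicative ergodic theorem for von Neumann algebra valued cocycles}, Comm.\ Math.\ Phys.\ 384 (2021).

\bibitem{br86} L.\ G.\ Brown, \emph{Lidskii's theorem in the type II case}, in: Ge\-o\-met\-ric methods in operator algebras (Kyoto, 1983), Pitman Res.\ Notes Math.\ Ser.\ 123, 1986.

\bibitem{d07} D.\ Damanik, \emph{Lyapunov exponents and spectral analysis of ergodic Schr\"odinger operators: a survey of Kotani theory and its applications}, arXiv:math-ph/0605054.

\bibitem{ds83} P.\ Deift, B.\ Simon, \emph{Almost periodic Schr\"odinger operators III. The absolutely continuous spectrum in one dimension}, Comm.\ Math.\ Phys.\ 90 (1983).

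\bibitem{dys09} K.\ Dykema, H.\ Schultz, \emph{Brown measure and iterates of the Aluthge transform for some operators arising from measurable actions}, Trans.\ Amer.\ Math.\ Soc.\ 361 (2009).

\bibitem{fk52} B.\ Fuglede, R.\ V.\ Kadison, \emph{Determinant theory in finite factors}, Ann.\ of Math.\ 55 (1952).

\bibitem{gk23} L.\ Ge, I.\ Kachkovskiy, \emph{Ballistic transport for one-dimensional quasiperiodic Schr\"odinger operators}, Comm.\ Pure Appl.\ Math.\ 76 (2023).

\bibitem{gp87} D.\ J.\ Gilbert, D.\ B.\ Pearson, \emph{On subordinacy and analysis of the spectrum of one-dimensional Schr\"odinger operators}, J.\ Math.\ Anal.\ Appl.\ 128 (1987).

\bibitem{gk98} I.\ Goldsheid, B.\ Khoruzhenko, \emph{Distribution of eigenvalues in non-Hermitian Anderson models}, Phys.\ Rev.\ Lett.\ 80 (1998).

\bibitem{hs07} U.\ Haagerup, H.\ Schultz, \emph{Brown measures of unbounded operators affiliated with a finite von Neumann algebra}, Math.\ Scand.\ 100 (2007).

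\bibitem{hs09} U.\ Haagerup, H.\ Schultz, \emph{Invariant subspaces for operators in a general II$_1$-factor}, Publ.\ Math.\ IH\'ES 109 (2009).

\bibitem{hn96} N.\ Hatano, D.\ R.\ Nelson, \emph{Localization transitions in non-Hermitian quantum mechanics}, Phys.\ Rev.\ Lett.\ 77 (1996).

\bibitem{jl99} S.\ Jitomirskaya, Y.\ Last, \emph{Power-law subordinacy and singular spectra I. Half-line operators}, Acta Math.\ 183 (1999).

\bibitem{ka16} I.\ Kachkovskiy, \emph{On transport properties of isotropic quasiperiodic XY spin chains}, Comm.\ Math.\ Phys.\ 345 (2016).

\bibitem{kps21} Y.\ Karpeshina, L.\ Parnovski, R.\ Shterenberg, \emph{Ballistic transport for Schr\"odinger operators with quasi-periodic potentials}, J.\ Math.\ Phys.\ 62 (2021).

\bibitem{kl00} A.\ Kiselev, Y.\ Last, \emph{Solutions, spectrum, and dynamics for Schr\"odinger operators on infinite domains}, Duke Math.\ J.\ 102 (2000).

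\bibitem{ko84} S.\ Kotani, \emph{Ljapunov indices determine absolutely continuous spectra of stationary random one-dimensional Schr\"odinger operators}, in: Stochastic analysis (Katata/Kyoto, 1982), North-Holland, 1984.

\bibitem{ks88} S.\ Kotani, B.\ Simon, \emph{Stochastic Schr\"odinger operators and Jacobi matrices on the strip}, Comm.\ Math.\ Phys.\ 119 (1988).

\bibitem{kr13} H.\ Kr\"uger, \emph{Absolutely continuous spectrum for quasi-periodic Schr\"odinger operators}, arXiv preprint, June 2013.

\bibitem{l93} Y.\ Last, \emph{A relation between a.c.\ spectrum of ergodic Jacobi matrices and the spectra of periodic approximants}, Comm.\ Math.\ Phys.\ 151 (1993).

\bibitem{ls99} Y.\ Last, B.\ Simon, \emph{Eigenfunctions, transfer matrices, and absolutely continuous spectrum of one-dimensional Schr\"odinger operators}, Invent.\ Math.\ 135 (1999).

\bibitem{mo09} L.\ G.\ Molinari, \emph{Non-Hermitian spectra and Anderson localization}, J.\ Phys.\ A 42 (2009).

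\bibitem{oc21} F.\ V.\ Oliveira, S.\ L.\ Carvalho, \emph{Kotani theory for ergodic matrix-like Jacobi operators}, arXiv:2105.11524.

\bibitem{oai26} OpenAI, \emph{Absolutely continuous spectrum for weak-disorder Anderson models in dimensions at least three}, preprint, 2026, github.com/openai/math.

\bibitem{sa21} C.\ Sadel, \emph{Transfer matrices for discrete Hermitian operators and absolutely continuous spectrum}, J.\ Funct.\ Anal.\ 281 (2021).

\bibitem{s83} B.\ Simon, \emph{Kotani theory for one dimensional stochastic Jacobi matrices}, Comm.\ Math.\ Phys.\ 89 (1983).

\bibitem{ye77} F.\ J.\ Yeadon, \emph{Ergodic theorems for semifinite von Neumann algebras I}, J.\ London Math.\ Soc.\ (2) 16 (1977).

\end{thebibliography}

\end{document}
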